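# Semiclassical limit of the spectral determinants of quantum mirror curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the genus zero part of the topological string/spectral theory conjecture for every toric Calabi–Yau threefold whose mirror curve has positive genus. In the 't Hooft limit, the exponent of the fermionic spectral traces is the generating function that relates the $A$- and $B$-periods of the mirror curve. We also find the leading behavior of the eigenvalues of the quantized curve as $\hbar\to\infty$. In particular, the ground state energy is governed by the value of the mirror map at the maximal conifold point.

## 1. Introduction

### 1.1. Introduction

A toric Calabi–Yau threefold determines a convex lattice polygon $\Delta$. Its mirror curve is the zero set of a Laurent polynomial in $e^x,e^y$ with Newton polygon $\Delta$, and its genus $g$ is the number of interior lattice points. Imposing $[x,y]=i\hbar$ turns the polynomial into a difference operator on $L^2(\mathbb R)$. The Fredholm determinant of this operator is an entire function of the $g$ interior coefficients,
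$$\Xi(\kappa,\hbar)=\sum_{N\in\mathbb Z_{\ge0}^g}Z(N,\hbar)\,\kappa^N,$$
and the numbers $Z(N,\hbar)$ are called the fermionic spectral traces.

The same curve carries the free energies $F_0,F_1,\dots$ of the topological string. Grassi, Hatsuda and Mariño [GHM] for $g=1$, and Codesido, Grassi and Mariño [CGM] in general, conjectured an exact formula for $\Xi$ in terms of string theory. A central consequence, formulated in [MZ, CGM], is that
$$\ln Z(N,\hbar)\sim\sum_{h\ge0}\hbar^{2-2h}F_h(\lambda)\qquad\text{as }\hbar\to\infty,\quad N/\hbar=\lambda, \tag{1.1}$$
where the free energies are taken in the maximal conifold frame. This is the sense in which the operator should define the string non-perturbatively. Since $\hbar$ is large, the usual Weyl asymptotics do not apply.

In this article we prove (1.1) at leading order for every polygon with $g\ge 1$, all positive boundary coefficients, and all $\lambda\in(0,\infty)^g$.

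A similar limit appears in the work of Lenells and Roussillon [LR] on integrals of the hyperbolic gamma function $s_b$. Their integrands behave like $e^{f/b^2}$ as $b\to0^+$. Strict concavity of $\operatorname{Re}f$ along horizontal lines localizes each integral at one saddle point, and the saddle value is recognized as a generating function through the differential equations it satisfies.

Our limit is of the same kind, with $b^2=2\pi/\hbar$. The quadratic form of each monomial in the operator is an integral along a horizontal line. For a wave function $e^{f/b^2}$ with the above concavity, the saddle value $L$ satisfies $\det D^2L=\pi^2$ as a function of the exponent vector of the monomial (Appendix A). For a general polygon there is no explicit integrand to analyze. We show instead that $\det D^2L\ge\pi^2$ for *every* wave function, so that the saddle point exponents are the extremal ones. A comparison principle then gives upper bounds, and Gaussian trial functions show that they are sharp.

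### 1.2. Relations to earlier works

Previous work on (1.1) relies on explicit kernels built from the quantum dilogarithm. These are available for special families, such as the three-term operators of Kashaev and Mariño [KM]. Mariño and Zakany [MZ], and then [CGM], compared the first terms of the small $\lambda$ expansions in examples. The planar matrix models were solved, at a physics level of rigor, for local $\mathbb P^1\times\mathbb P^1$ in [KMZ] and for further geometries in [Za]. Laptev, Schimmer and Takhtajan [LST] used coherent states to prove Weyl laws at fixed $\hbar$ for several of the operators. Doran, Kerr and Sinha Babu [DKS] proved, for certain families, the dilogarithm identities for conifold periods that the conjecture predicts. We are not aware of an earlier result on the limit (1.1) for a general polygon.

Several ingredients are borrowed. The equation $\det D^2L=\pi^2$ is the surface tension equation of dimer models [KOS]. Its relation to Harnack curves is due to [PR, MR, KO], and its relation to $F_0$ appears in [OY]. The change of variables in Lemma 4.2 is Lewy's transformation, used for dimers in [ADPZ]. Our way of computing a determinant from a Bergman density follows Berman [Be] and Berman and Boucksom [BB]. The passage from $\Xi$ to its coefficients uses an inequality of Gurvits [Gur].

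### 1.3. Outlook

We do not treat the terms with $h\ge1$ in (1.1), nor the exact formula at finite $\hbar$. Lemma 3.1 expresses $\Xi$ through weighted spaces of entire functions for every polygon. It may therefore give access to the corrections in cases where no explicit kernel is known.

### 1.4. Organization of the paper

Section 2 contains the two main theorems. Section 3 establishes the inequality on which both depend, and Sections 4 and 5 give their proofs. Appendix A describes a formal saddle point picture that parallels the argument.

### 1.5. Notation

We put $k=\hbar/2\pi=b^{-2}$. The area of $E\subset\mathbb R^2$ is $|E|$, and $dA$ is area measure. The subdifferential of a convex function $v$ is $\partial v$. For a concave function $u$, the Monge–Ampère measure is $\mathrm{MA}(u)(E)=|\partial(-u)(E)|$.

## 2. Main results

### 2.1. Definition of the spectral determinant

Let $\Delta\subset\mathbb R^2$ be a convex lattice polygon with interior lattice points $m_1,\dots,m_g$, where $g\geq1$ and $m_1=0$. Let $\mathcal B$ be a set of lattice points of $\partial\Delta$ that contains the vertices. Fix $\xi_n>0$ and $c_n\in\mathbb R$ for $n\in\mathcal B$.

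On $L^2(\mathbb R)$, let $y=-i\hbar\,d/dx$. For $m\in\mathbb R^2$ define
$$\mathsf E_m=e^{m\cdot(x,y)},\qquad q_m(\psi)=\|\mathsf E_m^{1/2}\psi\|^2\in[0,\infty].$$
The quantized curve is the form sum
$$\mathsf O=\sum_{n\in\mathcal B}\xi_ne^{kc_n}\,\mathsf E_n, \tag{2.1}$$
with dense form domain $\mathcal D=\{\psi: q_n(\psi)<\infty\text{ for all }n\in\mathcal B\}$. The coefficients in (2.1) are the mass parameters. They stay fixed if $c=0$, and otherwise they scale with $\hbar$.

Let $\mathsf A_j$ be the positive operator with quadratic form $\psi\mapsto q_{m_j}(\mathsf O^{-1/2}\psi)$. This is the symmetric version of the operator $\mathsf O^{-1}\mathsf E_{m_j}$ of [CGM], and $\mathsf A_1=\mathsf O^{-1}$. Lemma 4.3 shows that each $\mathsf A_j$ is well defined and of trace class. We set
$$\Xi(\kappa,\hbar)=\det\Big(1+\sum_{j=1}^g\kappa_j\mathsf A_j\Big)=\sum_N Z(N,\hbar)\,\kappa^N. \tag{2.2}$$

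### 2.2. The fermionic traces and the generating function of the periods

Let $P$ be a Laurent polynomial in two variables with Newton polygon $\Delta$. Its amoeba is the image of $\{P=0\}$ under the map that takes the logarithm of the modulus of each coordinate. Its Ronkin function $R_P$ and the associated concave function $u_P$ on $\Delta$ are
$$R_P(X)=\int_{[0,2\pi]^2}\ln\big|P(e^{X_1+i\theta_1},e^{X_2+i\theta_2})\big|\frac{d\theta}{4\pi^2},\qquad u_P(m)=\inf_X\big(R_P(X)-m\cdot X\big).$$
The function $R_P$ is affine on each component of the complement of the amoeba. The bounded components, called holes, have distinct gradients belonging to $\{m_1,\dots,m_g\}$ [PR]. Define
$$t_j(P)=u_P(m_j),\qquad \alpha_j(P)=\text{area of the hole with gradient }m_j,$$
with $\alpha_j(P)=0$ if there is no such hole.

We call $P$ a *Harnack polynomial* if its amoeba has the maximal possible area $\pi^2|\Delta|$. By [MR], this means that $\{P=0\}$ is a possibly singular Harnack curve, up to rescaling the variables.

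Let $\hat c$ be the least concave function on $\Delta$ with $\hat c(n)\ge c_n$ for $n\in\mathcal B$. We say that $P$ *has masses* $c$ if $u_P=\hat c$ on $\partial\Delta$. By Jensen's formula, this prescribes the moduli of the vertex coefficients and of the roots of the edge polynomials. For $c=0$, all these moduli equal $1$.

**Definition 2.1.** A function $\mathcal F\in C^1([0,\infty)^g)$ with $\mathcal F(0)=0$ is a *generating function of the periods* if
$$\frac{\partial\mathcal F}{\partial\alpha_j}\big(\alpha(P)\big)=t_j(P),\qquad j=1,\dots,g, \tag{2.3}$$
for every Harnack polynomial $P$ with masses $c$.

For $\alpha\in[0,\infty)^g$, let $u_\alpha$ be the continuous concave function on $\Delta$ such that
$$\mathrm{MA}(u_\alpha)=\pi^2dA+\sum_j\alpha_j\delta_{m_j}\ \text{ in }\operatorname{int}\Delta,\qquad u_\alpha=\hat c\ \text{ on }\partial\Delta. \tag{2.4}$$
It exists and is unique by [Ha]: on a bounded convex domain, the Dirichlet problem for a finite measure is uniquely solvable whenever the boundary data have a continuous concave extension. We write $t_j(\alpha)=u_\alpha(m_j)$.

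**Theorem 2.2** (Semiclassical limit of $Z$ and $\Xi$). *Let*
$$\mathcal F(\alpha)=\int_0^1\alpha\cdot t(\theta\alpha)\,d\theta. \tag{2.5}$$
*If $\hbar\to\infty$ and $N/\hbar\to\lambda\in(0,\infty)^g$, then*
$$\ln Z(N,\hbar)=-\frac{\hbar^2}{16\pi^4}\,\mathcal F(8\pi^3\lambda)+o(\hbar^2). \tag{2.6}$$
*If $\kappa_j=e^{\hbar s_j/2\pi}$, then, locally uniformly in $s\in\mathbb R^g$,*
$$\ln\Xi(\kappa,\hbar)=\frac{\hbar^2}{16\pi^4}\max_{\alpha\in[0,\infty)^g}\big(\alpha\cdot s-\mathcal F(\alpha)\big)+o(\hbar^2). \tag{2.7}$$
*Moreover, $\mathcal F$ is a generating function of the periods.*

Section 4 contains the proof.

Definition 2.1 is the usual $B$-model description of $F_0$. The number $\alpha_j(P)$ is the period of $y\,dx$ around a compact real oval of the curve. These $g$ periods vanish together at the maximal conifold point.

The number $t_j(P)$ is the mirror map. Indeed, suppose that the monomial $p_jz^{m_j}$ of a real polynomial $P$ has a large coefficient. Expanding the logarithm in $R_P$ gives
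$$t_j(P)=\ln|p_j|-\sum_{l\ge1}\frac{(-1)^l}{l}\,\Big[\Big(\frac{P}{p_jz^{m_j}}-1\Big)^l\Big]_{\text{constant term}}.$$
The signs of the coefficients of a Harnack polynomial account for the $B$-field in the conjecture. In the normalization of [MZ, CGM], the function $F_0$ in (1.1) satisfies $\partial F_0/\partial\lambda_j=-t_j/2\pi$ at $\lambda_j=\alpha_j/8\pi^3$. Thus (2.6) is the leading term of (1.1).

Equation (2.3) determines $\mathcal F$ on the whole orthant. Harnack curves with any prescribed masses arise as spectral curves of dimer models [GK, KOS]. For fixed boundary data, their hole areas take every value in $[0,\infty)^g$; see [KO] for the standard triangles and [Ol] for general polygons. These two facts are not used in the proofs.

### 2.3. The spectrum and the conifold point

Write the eigenvalues of $\mathsf O$ as $e^{E_0}\le e^{E_1}\le\cdots$.

**Theorem 2.3** (Semiclassical limit of the spectrum). *If $\hbar\to\infty$ and $l/\hbar\to\lambda\in[0,\infty)$, then*
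$$\frac{E_l}{\hbar}\longrightarrow\frac{t_1(8\pi^3\lambda,0,\dots,0)}{2\pi}. \tag{2.8}$$
*For each fixed $N\in\mathbb Z_{\ge0}^g$,*
$$\frac{\ln Z(N,\hbar)}{\hbar}\longrightarrow-\frac{N\cdot t(0)}{2\pi}. \tag{2.9}$$
*Moreover, if all $\xi_n\ge1$, then $E_0\ge\hbar\,t_1(0)/2\pi$ for every $\hbar>0$.*

This is proved in Section 5. We give two examples with $c=0$. Let $\Lambda$ be the Lobachevsky function, and let $v_3=3\Lambda(\pi/3)$ be the volume of the regular ideal tetrahedron.

* If $\Delta$ is a triangle with barycentric coordinates $p_1,p_2,p_3$, differentiation shows that $u_0=\frac{2|\Delta|}{\pi}\sum_i\Lambda(\pi p_i)$. For local $\mathbb P^2$ this gives $E_0/\hbar\to3v_3/2\pi^2$, the constant found in [MZ].
* For $\mathsf O=2\cosh x+2\cosh y+2\cosh(x+y)$, the relevant Harnack polynomial is the symbol of the Laplacian on the triangular lattice. Its Mahler measure is the spanning tree constant $5v_3/\pi$, so $E_0/\hbar\to5v_3/2\pi^2$.

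## 3. A Monge–Ampère inequality for horizontal integrals

In this section we bound $q_m(\psi)$ for all $m\in\Delta$ by its values at lattice points. The bound holds for every $k>0$.

Put $\mathsf X=(x,y)/k$. Then $[\mathsf X_1,\mathsf X_2]=2\pi i/k$ and $\mathsf E_m=e^{km\cdot\mathsf X}$. For $z,m\in\mathbb R^2$, let
$$\varphi_m(z)=\frac{|z|^2}{4\pi}-m\cdot z+\frac{\pi|m|^2}{2}=\frac{|z-2\pi m|^2}{4\pi}-\frac{\pi|m|^2}{2}.$$
Identify $\mathbb R^2$ with $\mathbb C$ in such a way that the Bargmann transform is holomorphic. This transform is a unitary map $\psi\mapsto f$ onto the space of entire functions in $L^2(e^{-k\varphi_0}dA)$.

For a unit vector $\psi$, the probability measure $|f|^2e^{-k\varphi_0}dA$ is called its Husimi measure. It is the convolution of the Wigner function of $\psi$ with a centered Gaussian of covariance $(\pi/k)I$; see [Fo].

**Lemma 3.1.** *For all $m,z\in\mathbb R^2$,*
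$$q_m(\psi)=\int|f|^2e^{-k\varphi_m}dA,\qquad |f(z)|^2e^{-k\varphi_m(z)}\le\frac{k}{4\pi^2}\,q_m(\psi). \tag{3.1}$$

*Proof.* Let $\|\psi\|=1$. The marginal of the Wigner function in the direction $m$ is the spectral measure of $m\cdot\mathsf X$. Hence the law of $m\cdot z$ under the Husimi measure is this spectral measure convolved with a Gaussian of variance $\pi|m|^2/k$. The expectation of $e^{km\cdot z}$ is therefore $e^{k\pi|m|^2/2}q_m(\psi)$, which is the first formula.

For fixed $z_0$, write $\varphi_m(z)=|z-z_0|^2/4\pi+2\operatorname{Re}h(z)$ with $h$ complex affine. Apply the sub-mean value inequality to $|fe^{-kh}|^2$ on circles centered at $z_0$. Since $\int e^{-k|z|^2/4\pi}dA=4\pi^2/k$, the second formula follows. $\square$

**Lemma 3.2.** *Let $0\ne\psi\in\mathcal D$. The function $L(m)=k^{-1}\ln q_m(\psi)$ is continuous and convex on $\Delta$. In the interior it is smooth and satisfies $\det D^2L\ge\pi^2$.*

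*Proof.* For $m\in\Delta$ we have $e^{km\cdot z}\le\sum_{n\in\mathcal B}e^{kn\cdot z}$. Continuity on $\Delta$ and smoothness in the interior follow from (3.1) by dominated convergence.

Let $m$ be an interior point. Differentiating (3.1) twice gives $D^2L(m)=kC-\pi I$, where $C$ is the covariance matrix of the probability measure proportional to $|f|^2e^{-k\varphi_m}dA$. By the second expression for $\varphi_m$, this measure is a translate of the Husimi measure of the state $f(\cdot+2\pi m)$. It has finite moments because $m$ is interior.

It follows that $C=\Sigma+(\pi/k)I$, where $\Sigma$ is the covariance matrix of $\mathsf X$ in that state. Thus $D^2L=k\Sigma\ge0$. The Robertson–Schrödinger uncertainty relation states that $\det\Sigma\ge\frac14(2\pi/k)^2$, which gives the claim. $\square$

**Proposition 3.3.** *For all $k>0$, $\alpha\in[0,\infty)^g$, $\psi\in\mathcal D$ and $m\in\Delta$,*
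$$e^{ku_\alpha(m)}q_m(\psi)\le\max\Big\{\max_{n\in\mathcal B}e^{kc_n}q_n(\psi),\ \max_{j:\,\alpha_j>0}e^{kt_j(\alpha)}q_{m_j}(\psi)\Big\}. \tag{3.2}$$

*Proof.* Assume $\psi\neq0$. Put $u=u_\alpha$ and $\Omega=\operatorname{int}\Delta\setminus\{m_j:\alpha_j>0\}$. We claim that $L+u$ attains its maximum over $\Delta$ on $\partial\Omega$.

Suppose not. For small $\varepsilon>0$, the function $v=L+\varepsilon|m|^2$ then satisfies
$$\max_{\partial\Omega}(v+u)<a<\max_\Delta(v+u)$$
for some $a$. The set $E=\{v+u>a\}$ is open and nonempty, and its closure lies in $\Omega$.

Take $m^0\in E$ and $p=\nabla v(m^0)$. For $m\in\partial E$, convexity of $v$ gives
$$a-u(m)-p\cdot m=v(m)-p\cdot m\ge v(m^0)-p\cdot m^0>a-u(m^0)-p\cdot m^0.$$
So the convex function $-u(m)-p\cdot m$ has a minimum in $E$, and $p\in\partial(-u)(E)$. Since $\nabla v$ is injective, Lemma 3.2 and (2.4) yield
$$\pi^2|E|<\int_E\det D^2v\,dA=|\nabla v(E)|\le\mathrm{MA}(u)(E)=\pi^2|E|.$$
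This contradiction proves the claim.

The points $n\in\mathcal B$ with $\hat c(n)=c_n$ divide $\partial\Delta$ into segments on which $u$ is affine. On each segment $L+u$ is convex, so it is largest at an endpoint. This proves (3.2). $\square$

## 4. Semiclassical limit of $Z$ and $\Xi$: Proof of Theorem 2.2

### 4.1. Proof of the asymptotic formulas (2.6) and (2.7)

We first choose the value of $\alpha$ that corresponds to a given $s$.

**Lemma 4.1.** *The map $\alpha\mapsto t(\alpha)$ is continuous, and $\alpha_j\le C\,(t_j(\alpha)-\min\hat c)^2$ for a constant $C$. For each $s\in\mathbb R^g$ there is an $\alpha\in[0,\infty)^g$ such that*
$$s_j\le t_j(\alpha)\ \text{ for all } j,\qquad s_j=t_j(\alpha)\ \text{ whenever }\alpha_j>0. \tag{4.1}$$

*Proof.* We use three standard facts [Gut]: superadditivity of the Monge–Ampère measure, the comparison principle, and Aleksandrov's estimate. Let $v$ be the concave function with zero boundary values and $\mathrm{MA}(v)=\sum_j|\alpha_j-\alpha'_j|\delta_{m_j}$. The first two facts give $|u_\alpha-u_{\alpha'}|\le v$, and the third gives $v\le C|\alpha-\alpha'|^{1/2}$. Hence $t$ is continuous.

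By concavity, $u_\alpha\ge\min\hat c$. Every $X\in\partial(-u_\alpha)(m_j)$ therefore satisfies
$$|X|\operatorname{dist}(m_j,\partial\Delta)\le t_j(\alpha)-\min\hat c.$$
The set of such $X$ has area $\alpha_j$, which gives the stated bound.

Choose $T$ so large that $\alpha_j=T$ implies $t_j(\alpha)>s_j$. Compose the map $\alpha\mapsto\alpha+s-t(\alpha)$ with the nearest point projection onto $[0,T]^g$. Brouwer's theorem provides a fixed point. None of its coordinates equals $T$, so it satisfies (4.1). $\square$

For $\alpha\in[0,\infty)^g$, define
$$V_\alpha(z)=\min_{m\in\Delta}\big(\varphi_m(z)-u_\alpha(m)\big). \tag{4.2}$$
The function being minimized is strongly convex in $m$. Its unique minimizer $m(z)$ is characterized by
$$X(z):=z-\pi m(z)\in\partial(-u_\alpha)(m(z)).$$
In particular, $D_j=\{z:m(z)=m_j\}$ is a translate of $\partial(-u_\alpha)(m_j)$. It is a compact convex set of area $\alpha_j$. Put
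$$d_j=\varphi_{m_j}-t_j(\alpha)-V_\alpha.$$
Testing (4.2) at $m_j$ and at the vertices, and using that $m_j$ is interior, we find
$$d_j\ge0,\qquad \{d_j=0\}=D_j,\qquad d_j(z)\ge C^{-1}|z|-C. \tag{4.3}$$

**Lemma 4.2.** *The function $V_\alpha$ is of class $C^{1,1}$ and subharmonic.*

*Proof.* We have $V_\alpha=|z|^2/4\pi-G$, where $G$ is the Legendre transform of the strongly convex function $\pi|m|^2/2-u_\alpha(m)$. Hence $G$ is $C^{1,1}$, its gradient is $m(z)$, and $H=D^2G$ satisfies $0\le H\le I/\pi$ almost everywhere.

Let $B$ be a closed disk. Let $E$ consist of the points of $m(B)\cap\operatorname{int}\Delta$ at which $u_\alpha$ is differentiable. Then $|E|=|m(B)|$ and $\partial(-u_\alpha)(E)\subset X(B)$. By (2.4) and the area formula,
$$\pi^2\int_B\det H\,dA=\pi^2|E|\le|X(B)|\le\int_B\det(I-\pi H)\,dA.$$
Since $\det(I-\pi H)=1-\pi\operatorname{tr}H+\pi^2\det H$, it follows that $\operatorname{tr}H\le1/\pi$ almost everywhere. The Laplacian of $V_\alpha$ equals $1/\pi-\operatorname{tr}H$, so it is nonnegative. $\square$

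For $\kappa\in[0,\infty)^g$, introduce the weight and the Bergman function
$$w_\kappa=\sum_{n\in\mathcal B}\xi_ne^{k(c_n-\varphi_n)}+\sum_j\kappa_je^{-k\varphi_{m_j}},\qquad K_\kappa(z)=\sup_{f}\frac{|f(z)|^2}{\int|f|^2w_\kappa\,dA}.$$
The supremum is over the transforms of nonzero elements of $\mathcal D$. Let $C_0=\max\{1,\max_n\xi_n^{-1}\}$.

Suppose that $\kappa_j=e^{kt_j(\alpha)}$ whenever $\alpha_j>0$. Then the right-hand side of (3.2) is at most $C_0\int|f|^2w_\kappa\,dA$. Applying (3.1) and (3.2) with $m=m(z)$ gives
$$K_\kappa(z)\le C_0\,\frac{k}{4\pi^2}\,e^{kV_\alpha(z)}. \tag{4.4}$$

**Lemma 4.3.** *The operator $\mathsf O$ has a bounded inverse and each $\mathsf A_j$ is of trace class. For $k\ge1$,*
$$\operatorname{Tr}\mathsf A_j\le Ck\,e^{-kt_j(0)}. \tag{4.5}$$
*For $\kappa\in[0,\infty)^g$,*
$$\frac{\partial\ln\Xi}{\partial\kappa_j}=\int K_\kappa\,e^{-k\varphi_{m_j}}dA. \tag{4.6}$$

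*Proof.* Proposition 3.3 with $\alpha=0$ bounds each $q_{m_j}$ by a multiple of the form of $\mathsf O$. This includes $q_0=\|\cdot\|^2$. Hence $\mathsf O^{-1}$ and the $\mathsf A_j$ are bounded.

Let $\mathsf S=(1+\sum_i\kappa_i\mathsf A_i)^{-1/2}$. The operator $\mathsf O^{-1/2}\mathsf S$ carries an orthonormal basis of $L^2(\mathbb R)$ to an orthonormal basis $(f_l)$ of $\mathcal D$ for the norm of $L^2(w_\kappa\,dA)$. Since $K_\kappa=\sum_l|f_l|^2$, formula (3.1) gives
$$\operatorname{Tr}(\mathsf S\mathsf A_j\mathsf S)=\int K_\kappa\,e^{-k\varphi_{m_j}}dA.$$
For $\kappa=0$, use (4.3) and (4.4) with $\alpha=0$. They show that this trace is finite and satisfies (4.5). For general $\kappa$, the left-hand side is the logarithmic derivative in (4.6). $\square$

Now fix $s\in\mathbb R^g$, take $\alpha$ as in (4.1), and put $\kappa_j=e^{ks_j}$ and $V=V_\alpha$. Define
$$\rho_{j,k}(z)=\frac{4\pi^2}{k}K_\kappa(z)\,e^{k(s_j-\varphi_{m_j}(z))}.$$
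By (3.1), (4.1) and (4.4),
$$0\le\rho_{j,k}\le\min\{1,\;C_0e^{-kd_j}\}. \tag{4.7}$$
The following lemma gives the matching lower bound.

**Lemma 4.4.** *If $z_0$ is an interior point of $D_j$, then $\rho_{j,k}(z_0)\to1$ as $k\to\infty$.*

*Proof.* Here $\alpha_j>0$, so $s_j=t_j(\alpha)$ and $V=\varphi_{m_j}-s_j$ on $D_j$. Let $B$ be a closed disk of radius $2r$ centered at $z_0$ and contained in $\operatorname{int}D_j$.

We have $c_n\le u_\alpha(n)$ and $s_i\le u_\alpha(m_i)$, and the minimizer in (4.2) is unique. Therefore
$$w_\kappa\le Ce^{-kV}\ \text{ on }\mathbb C,\qquad w_\kappa=(1+o(1))\,e^{-kV}\ \text{ uniformly on }B. \tag{4.8}$$

On $B$, write $V=|z-z_0|^2/4\pi+2\operatorname{Re}h$ with $h$ complex affine. Choose a smooth function $0\le\chi\le1$ that is supported in $B$ and equals $1$ for $|z-z_0|\le r$. Hörmander's theorem [Hö] gives a solution of $\bar\partial v=e^{kh}\bar\partial\chi$ with
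$$\int|v|^2e^{-kV}dA\le\int_B\frac{|e^{kh}\bar\partial\chi|^2}{k\,\partial\bar\partial V}\,e^{-kV}dA=O\big(e^{-kr^2/4\pi}\big). \tag{4.9}$$
To justify this for our weight, apply the theorem to the mollifications of $V$ plus $\varepsilon|z|^2$ and pass to a weak limit. By Lemma 4.2, these weights are strictly subharmonic and decrease to $V$. On $B$ they eventually have $\partial\bar\partial\ge1/4\pi=\partial\bar\partial V$.

The function $f=\chi e^{kh}-v$ is entire. It lies in $L^2(e^{-kV}dA)$, so it is the transform of an element of $\mathcal D$. From (4.8) and (4.9),
$$\int|f|^2w_\kappa\,dA=(1+o(1))\,\frac{4\pi^2}{k}.$$
Since $v$ is holomorphic for $|z-z_0|<r$, the sub-mean value inequality and (4.9) show that $|v(z_0)|^2e^{-kV(z_0)}\to0$. Hence $|f(z_0)|^2e^{-kV(z_0)}\to1$. Using $f$ in the definition of $K_\kappa$ gives $\liminf\rho_{j,k}(z_0)\ge1$, and (4.7) gives the reverse inequality. $\square$

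We also need to recover single coefficients of $\Xi$ from its values.

**Lemma 4.5.** *All $Z(N,\hbar)$ are positive, and*
$$Z(N,\hbar)\le\inf_{\kappa\in(0,\infty)^g}\frac{\Xi(\kappa,\hbar)}{\kappa^N}\le Z(N,\hbar)\prod_je\sqrt{N_j+1}. \tag{4.10}$$

*Proof.* Up to a multinomial coefficient, $Z(N,\hbar)$ is the trace of $\bigotimes_j\mathsf A_j^{\otimes N_j}$ against the projection onto antisymmetric tensors. Each $\mathsf A_j$ is positive and injective, so $Z(N,\hbar)>0$. The first inequality follows.

For the second, set $\kappa_j=0$ whenever $N_j=0$ and discard these variables. Gurvits [Gur] proved the following. If a polynomial $p$ has nonnegative coefficients and no zeros with all $\operatorname{Im}\kappa_j>0$, then its coefficient of $\kappa^N$ is at least
$$\prod_j\frac{N_j^{N_j}e^{-N_j}}{N_j!}\ \inf_{\kappa>0}\frac{p(\kappa)}{\kappa^N}.$$
Let $\Xi_M$ be defined by compressing the $\mathsf A_j$ to the first $M$ vectors of an orthonormal basis. It satisfies these hypotheses, because a matrix with positive definite imaginary part is invertible.

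As $M\to\infty$, we have $\Xi_M\to\Xi$ locally uniformly, so the coefficients converge. The functions $\ln(\Xi_M/\kappa^N)$ are convex in $\ln\kappa$. Their limit is coercive, since all coefficients of $\Xi$ are positive and all remaining $N_j\ge1$. Hence the infima converge as well. The bound $n!\le e\sqrt n\,(n/e)^n$ completes the proof. $\square$

We can now prove the two formulas. Put
$$\mathcal J_k(s)=\frac{4\pi^2}{k^2}\ln\Xi(e^{ks_1},\dots,e^{ks_g},\hbar).$$
This function is nonnegative and convex, because $\Xi$ has positive coefficients and constant term $1$. By (4.3), (4.6), (4.7), Lemma 4.4 and dominated convergence,
$$\frac{\partial\mathcal J_k}{\partial s_j}(s)=\int\rho_{j,k}\,dA\longrightarrow|D_j|=\alpha_j. \tag{4.11}$$
In particular, the solution $\alpha=\alpha(s)$ of (4.1) is unique. By Lemma 4.1, the map $s\mapsto\alpha(s)$ is locally bounded and has a closed graph, so it is continuous.

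If $s_j<t_j(0)$ for all $j$, then (4.5) gives
$$0\le\ln\Xi\le\sum_je^{ks_j}\operatorname{Tr}\mathsf A_j\longrightarrow0. \tag{4.12}$$
Integrate (4.11) along segments starting at such a point. By convexity, the directional derivative on a segment lies between its values at the endpoints, so dominated convergence applies. Thus $\mathcal J_k$ converges pointwise, and hence locally uniformly, to a convex $C^1$ function $\mathcal J$ with
$$\nabla\mathcal J(s)=\alpha(s),\qquad \min\mathcal J=0.$$

For $\alpha\in[0,\infty)^g$, the pair $(t(\alpha),\alpha)$ satisfies (4.1). So the supremum
$$\mathcal J^*(\alpha)=\sup_s\big(\alpha\cdot s-\mathcal J(s)\big)$$
is attained at $s=t(\alpha)$. Consequently,
$$t(\alpha)\cdot(\alpha'-\alpha)\le\mathcal J^*(\alpha')-\mathcal J^*(\alpha)\le t(\alpha')\cdot(\alpha'-\alpha).$$
Since $t$ is continuous and $\mathcal J^*(0)=0$, we conclude that
$$\mathcal J^*=\mathcal F\in C^1([0,\infty)^g),\qquad \nabla\mathcal F=t. \tag{4.13}$$
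Formula (2.7) follows by Legendre duality, because $\nabla\mathcal J$ takes values in $[0,\infty)^g$ and $k^2/4\pi^2=\hbar^2/16\pi^4$.

Finally, let $\alpha^{(k)}=4\pi^2N/k$ tend to $\alpha=8\pi^3\lambda\in(0,\infty)^g$. By (4.10),
$$\frac{4\pi^2}{k^2}\ln Z(N,\hbar)=\inf_s\big(\mathcal J_k(s)-\alpha^{(k)}\cdot s\big)+o(1).$$
All $\alpha_j$ are positive, so (4.1) shows that $t(\alpha)$ is the only minimizer of the convex function $\mathcal J(s)-\alpha\cdot s$. The infima therefore converge to $-\mathcal F(\alpha)$. This proves (2.6).

### 4.2. $\mathcal F$ and the periods of the mirror curve

The last assertion of Theorem 2.2 follows from (4.13) and the next proposition. The proposition restates known results on amoebas in the form we need.

**Proposition 4.6.** *If $P$ is a Harnack polynomial with masses $c$, then $u_P=u_{\alpha(P)}$.*

*Proof.* Let $\mathcal A$ be the amoeba, and let $\mu(Y)=|\partial R_P(Y)|$. Passare and Rullgård [PR] proved that $\mu$ has total mass $|\Delta|$ and that $\mu\ge\pi^{-2}dA$ on $\mathcal A$. Since $|\mathcal A|=\pi^2|\Delta|$, it follows that $\mu=\pi^{-2}dA|_{\mathcal A}$.

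The function $u_P$ is finite, concave and upper semicontinuous on a polygon, so it is continuous. Let $E\subset\operatorname{int}\Delta$ be compact, and put
$$Y=\partial(-u_P)(E)=\{X:\partial R_P(X)\cap E\ne\emptyset\}.$$
The set $\partial R_P(Y)$ contains $E$. Any other element of it is a subgradient at a point where $R_P$ is not differentiable. Such points have zero area, and hence zero $\mu$-measure. Thus $\mu(Y)=|E|$, which means that $|Y\cap\mathcal A|=\pi^2|E|$.

The rest of $Y$ is the union of the holes whose gradients lie in $E$. Therefore
$$\mathrm{MA}(u_P)=\pi^2dA+\sum_j\alpha_j(P)\,\delta_{m_j}.$$
Since $u_P=\hat c$ on $\partial\Delta$, uniqueness in (2.4) gives the result. $\square$

Evaluating at $m_j$ gives $t_j(P)=t_j(\alpha(P))$. By (4.13), this is equation (2.3), and Theorem 2.2 is proved.

## 5. Semiclassical limit of the spectrum: Proof of Theorem 2.3

### 5.1. Proof of the asymptotic formula (2.8)

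Fix $j$ and write the eigenvalues of $\mathsf A_j$ in decreasing order as $e^{-E_l^{(j)}}$, $l\ge0$. Thus $E_l^{(1)}=E_l$. Let $\tau(a)=t_j(ae_j)$, where $e_j$ is the $j$th coordinate vector.

The arguments of Section 4.1 do not require the list of interior points to be complete. We apply them to the single point $m_j$, with $\kappa_i=\alpha_i=0$ for $i\neq j$. Uniqueness in (4.1) shows that $\tau$ is injective. By Lemma 4.1 it is continuous and tends to infinity, so it is strictly increasing.

The solution of (4.1) is therefore $a(s)=0$ for $s\le\tau(0)$ and $a(s)=\tau^{-1}(s)$ otherwise. Formula (4.11) becomes
$$\frac{4\pi^2}{k}\,\sigma(s)\to a(s),\qquad\text{where }\ \sigma(s)=\sum_l\frac{1}{1+e^{E_l^{(j)}-ks}}.$$
Let $\nu(s)=\#\{l:E_l^{(j)}\le ks\}$. For $\varepsilon>0$, termwise comparison gives
$$\sigma(s-\varepsilon)-2e^{-k\varepsilon}\sigma(s)\le\nu(s)\le(1+e^{-k\varepsilon})\,\sigma(s+\varepsilon).$$
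Since $a$ is continuous, $4\pi^2\nu(s)/k\to a(s)$.

Suppose that $4\pi^2l/k\to a_0\ge0$. For $s>\tau(a_0)$, we eventually have $\nu(s)>l$. For $s<\tau(a_0)$, we eventually have $\nu(s)\le l$. The latter follows from the limit above if $a_0>0$, and from (4.5) if $a_0=0$. Hence
$$E_l^{(j)}/k\longrightarrow t_j(a_0e_j). \tag{5.1}$$
The case $j=1$ is (2.8).

### 5.2. The traces and the conifold point

Fix $N\ne0$ and $\varepsilon>0$. Take $s_j=t_j(0)-\varepsilon$ in the inequality $Z(N,\hbar)\le\Xi\,e^{-kN\cdot s}$. By (4.12),
$$\limsup k^{-1}\ln Z(N,\hbar)\le-\sum_jN_j\big(t_j(0)-\varepsilon\big).$$

Put $|N|=\sum_jN_j$. By (5.1), for large $k$ each $\mathsf A_j$ has at least $|N|$ eigenvalues greater than $e^{-k(t_j(0)+\varepsilon)}$. For every $s\in\mathbb R^g$ and every $j$, it follows that
$$\ln\Xi\ge\ln\det(1+e^{ks_j}\mathsf A_j)\ge|N|\,k\,\big(s_j-t_j(0)-\varepsilon\big).$$
Average these inequalities with weights $N_j/|N|$ and apply (4.10). This gives
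$$\liminf k^{-1}\ln Z(N,\hbar)\ge-\sum_jN_j\big(t_j(0)+\varepsilon\big).$$
Letting $\varepsilon\to0$ proves (2.9).

If all $\xi_n\ge1$, Proposition 3.3 with $\alpha=0$ and $m=0$ gives $\mathsf O\ge e^{kt_1(0)}$ for every $k>0$. This is the last assertion of Theorem 2.3.

## Appendix A. Semiclassical limit of the dual difference equation

This appendix is motivation only. Its asymptotic statements are formal, and none of the proofs depends on them.

Regard $\psi$ as a function of $\mathsf X_1$. For $m=(\mu,\nu)$, the form $q_m$ is an integral along a horizontal line:
$$q_m(\psi)=\int_{\mathbb R}e^{\mu X/b^2}\,|\psi(X-i\pi\nu)|^2\,dX.$$
Suppose, as in [LR], that $\psi\approx e^{f/b^2}$ with $\operatorname{Re}f''<0$ in a strip. The integral is then dominated by the single point $\zeta=X-i\pi\nu$ at which $\mu+2\operatorname{Re}f'(\zeta)=0$. Thus
$$L(m)=\mu X+2\operatorname{Re}f(\zeta),\qquad \nabla L=\big(X,\;2\pi\operatorname{Im}f'(\zeta)\big).$$
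Writing $f''(\zeta)=-p+ir$ with $p>0$, implicit differentiation gives
$$D^2L=\frac{1}{2p}\begin{pmatrix}1&2\pi r\\2\pi r&4\pi^2(p^2+r^2)\end{pmatrix},\qquad\det D^2L=\pi^2.$$
This is the case of equality in Lemma 3.2.

The operators $e^{\mathsf X_1}$ and $e^{\mathsf X_2}$ formally commute with $\mathsf O$. One therefore expects an eigenfunction to satisfy a second difference equation $P(e^{\mathsf X_1},e^{\mathsf X_2})\psi=0$, whose Planck constant $2\pi b^2$ is small. In the limit this becomes $P(e^\zeta,e^\eta)=0$ with $\eta=-2\pi if'(\zeta)$, so $f$ is a generating function for the curve.

The saddle point equations read $(\zeta,\eta)=\nabla L+i\pi(-\nu,\mu)$. Hence $\nabla L$ sweeps out the amoeba, and lattice values of $m$ correspond to real points of the curve. This suggests that $L=-u_P$, up to a constant, for a Harnack polynomial $P$.

The simplest example is $f(\zeta)=\operatorname{Li}_2(e^\zeta)/2\pi i$ in the strip $-\pi<\operatorname{Im}\zeta<0$. Up to a quadratic polynomial, it is the exponent of the factor $1/s_b(x+iQ/2)$, $Q=b+b^{-1}$, in the integrand of the function $\mathcal M$ of [LR]. The curve is $e^\zeta+e^\eta=1$, and $-L$ is the function $u_0$ of Section 2.3 for the triangle with vertices $(0,0)$, $(1,0)$, $(0,1)$.
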